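# Biduality and distance in o–O spaces without approximation assumptions, and a separable space that is not a Lipschitz retract of its bidual

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under approximation assumptions, Perfekt proved that a space $M$ defined by a big-O condition is the bidual of the corresponding little-o space $M_0$, and computed the distance to $M_0$. We determine the bidual and the distance exactly, with no approximation assumption. In particular, his two assumptions are equivalent. Under a compactness hypothesis, we select nearest points by a map that is uniformly continuous on bounded sets, and $(2+\varepsilon)$-Lipschitz when linear approximating operators exist. Finally, we construct a pair with no Hölder retraction of any exponent. This answers negatively the separable case of Lindenstrauss's question whether every Banach space is a Lipschitz retract of its bidual.

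## 1. Setting and results

Let $X$ be a reflexive Banach space, $Y$ a Banach space, and $\mathcal L$ a family of bounded operators $X\to Y$. Let $\mathcal K$ be a collection of subsets of $\mathcal L$ that contains $\emptyset$, is closed under finite unions, and covers $\mathcal L$. Assume that $\sup_{L\in K}\|L\|<\infty$ for each $K\in\mathcal K$. Put
$$
\|x\|=\sup_{L\in\mathcal L}\|Lx\|,\qquad \lambda(x)=\inf_{K\in\mathcal K}\ \sup_{L\notin K}\|Lx\|,
$$
$$
M=\{x\in X:\|x\|<\infty\},\qquad M_0=\{x\in M:\lambda(x)=0\}.
$$
We assume that $(M,\|\cdot\|)$ is a Banach space continuously contained in $X$. Write $\iota:M_0\to X$ for the inclusion and $B_E$ for the closed unit ball of a space $E$.

In Perfekt's setting [P1], $X$ is separable and $\mathcal K$ consists of the compact sets of a locally compact, $\sigma$-compact topology on $\mathcal L$ for which every map $L\mapsto Lx$ is continuous. These sets are norm bounded by the uniform boundedness principle, and $\lambda(x)=\limsup_{L\to\infty}\|Lx\|$.

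### Previous results

The known general theorems require one of the following assumptions.

* **(A)** Every $x\in M$ is the limit in $X$ of a bounded sequence in $M_0$.
* **(B)** Every $x\in M$ is the limit in $X$ of a sequence $x_k\in M_0$ with $\|x_k\|\le\|x\|$.

Perfekt [P1] proved under (A) that $\iota^{**}$ is an isomorphism of $M_0^{**}$ onto $M$ and that $\operatorname{dist}(x,M_0)=\lambda(x)$. Under (B), the isomorphism is isometric [P1] and $M_0$ is an M-ideal in $M$ [P2]. D'Onofrio, Greco, Perfekt, Sbordone and Schiattarella [DGPSS] constructed a predual of $M$ without either assumption. Werner [We] removed separability and $\sigma$-compactness from the biduality and M-ideal theorems, retaining (B). For particular spaces more is known. For instance, the little Lipschitz space of a compact metric space is always an M-ideal in its bidual [K1].

The metric projection onto an M-ideal has a continuous selection, by a theorem of Holmes, Scranton and Ward (see [HWW, Section II.1]). Stronger regularity is connected with Lindenstrauss's question [L] whether every Banach space is a Lipschitz retract of its bidual. Kalton [K2] gave a nonseparable counterexample, and a positive answer for spaces with an unconditional finite-dimensional decomposition. The separable case is recorded as open in [S] (May 2026), and I know of no later solution.

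### New results

Let $M_*$ be the norm closure in $M^*$ of the restrictions of functionals in $X^*$. It norms $M$, and $B_M$ is weakly compact in $X$. The bipolar theorem therefore gives $M=(M_*)^*$, as in [DGPSS]. On bounded sets, the resulting weak\* topology is the weak topology of $X$. Define
$$W=\text{the weak* closure of }M_0\text{ in }M.$$

**Theorem 1.** *The following hold with no approximation assumption.*

1. *The map $\iota^{**}$ is an isometry of $M_0^{**}$ onto $W$, and $B_W$ is the closure of $B_{M_0}$ in $X$.*
2. *The space $M_0$ is an M-ideal in its bidual $W$.*
3. *For every $x\in M$,*
$$\operatorname{dist}(x,M_0)=\max\{\lambda(x),\operatorname{dist}(x,W)\}.$$

*In particular, (A), (B), and weak\* density of $M_0$ in $M$ are equivalent.*

Thus Perfekt's isomorphism is always an isometry. To obtain it, one only has to check that no nonzero element of $M_*$ vanishes on $M_0$.

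**Theorem 2.** *Suppose that $\mathcal K$ has a cofinal sequence and that $\iota$ is compact.*

1. *There is a map $R:W\to M_0$, uniformly continuous on bounded sets, such that*
$$\|x-Rx\|=\operatorname{dist}(x,M_0)=\lambda(x)\qquad(x\in W).$$
2. *Suppose also that there are uniformly bounded compact linear operators $S_k:W\to M_0$ with $\sup_{x\in B_W}\|S_kx-x\|_X\to0$. Then, for every $\varepsilon>0$, the map $R$ can be chosen $(2+\varepsilon)$-Lipschitz.*

Part 2 applies to the Bloch space, using dilations. It also applies to Hölder spaces on compact subsets of $\mathbb R^d$, using a linear Whitney extension followed by mollification. The number $2$ cannot be lowered, even for $c_0\subset\ell_\infty$ [BL, Example 1.5]. The compactness hypothesis excludes $BMO\subset L^2$.

The next theorem shows that part 1 cannot be improved to any Hölder estimate, even if we give up nearest points.

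**Theorem 3.** *There is a real pair $(M_0,M)$ in Perfekt's setting, satisfying (B) and with $\iota$ compact, such that:*

* *$M_0$ is isomorphic to a subspace of $c_0$;*
* *for no $\theta\in(0,1]$ is there a $\theta$-Hölder map $B_M\to M_0$ that is the identity on $B_{M_0}$.*

*In particular, some closed subspace of $c_0$ is not a Lipschitz retract of its bidual.*

## 2. Biduality and distance

The following lemma says that approximants can be made to act like multiplication by a scalar cut-off. The averaging device is familiar from M-ideal theory; compare [We, Theorem 2.1].

**Lemma 4.** *Let $A\subset M$ be bounded. Let $\sigma_k:A\to M_0$ be uniformly bounded maps, each with relatively compact range, such that $\sup_{x\in A}\|\sigma_kx-x\|_X\to0$. Given $K\in\mathcal K$ and $\varepsilon>0$, there are a convex combination $\varphi$ of the $\sigma_k$, a set $K'\in\mathcal K$, and a function $t$ on $\mathcal L$ with $1_K\le t\le1_{K'}$, such that*
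$$
\|\varphi x-x\|_X\le\varepsilon,\qquad \|L\varphi x-t(L)Lx\|\le\varepsilon\qquad(x\in A,\ L\in\mathcal L).
$$

*Proof.* Let $\|\sigma_kx\|\le C$ and choose an integer $m>2C/\varepsilon$. Starting from $K_0=K$, choose inductively $k_j$ and then $K_j\supset K_{j-1}$ in $\mathcal K$, for $1\le j\le m$, so that for all $x\in A$ we have $\|\sigma_{k_j}x-x\|_X\le\varepsilon$ and
$$
\|L\sigma_{k_j}x-Lx\|\le\varepsilon/2\quad(L\in K_{j-1}),\qquad
\|L\sigma_{k_j}x\|\le\varepsilon/2\quad(L\notin K_j).
$$
This is possible because $K_{j-1}$ is norm bounded and $\sigma_{k_j}(A)$ is relatively compact in $M_0$. Set
$$\varphi=\frac1m\sum_{j=1}^m\sigma_{k_j},\qquad t=\frac1m\sum_{j=1}^m1_{K_{j-1}},\qquad K'=K_m.$$
For fixed $L$, the quantity $\|L\sigma_{k_j}x-1_{K_{j-1}}(L)Lx\|$ is at most $\varepsilon/2$ unless $L\in K_j\setminus K_{j-1}$. That happens for at most one $j$, and the quantity is then at most $C$. Averaging proves the lemma. ∎

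**Proof of Theorem 1.** (1) Let $D$ be the closure of $B_{M_0}$ in $X$. It is an absolutely convex, weak\* compact subset of $B_W$. Put $W'=\bigcup_n nD$, so that $M_0\subset W'\subset W$.

Lemma 4 applies to $A=\{x\}$ for every $x\in W'$. It gives $y\in M_0$ with $\|y-x\|_X\le\varepsilon$ and $\|y\|\le\|x\|+\varepsilon$. Hence $W'\cap B_M=D$. By the Krein–Šmulian theorem, $W'$ is weak\* closed. Thus $W'=W$ and $B_W=D$.

By Goldstine's theorem and weak\* compactness, $\iota^{**}$ maps $B_{M_0^{**}}$ onto $D$. It remains to prove injectivity. Suppose $0\ne m\in B_{M_0^{**}}$ and $\iota^{**}m=0$. Choose $\psi\in M_0^*$ with $\operatorname{Re}m(\psi)>1$. The convex set
$$C=\{y\in B_{M_0}:\operatorname{Re}\psi(y)>1\}$$
has $m$ in its weak\* closure. Consequently $0$ lies in its weak closure in $X$, and hence in its norm closure in $X$. Lemma 4 with $A=\{0\}$ shows that $C$ contains elements of arbitrarily small $M$-norm. This is impossible.

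(2) We use the three-ball criterion [HWW, Theorem I.2.2]. Given $x\in B_W$, $y_1,y_2,y_3\in B_{M_0}$ and $\varepsilon>0$, it suffices to find $y\in M_0$ with $\|x+y_i-y\|\le1+2\varepsilon$ for each $i$.

Choose $K$ so that $\|Ly_i\|\le\varepsilon$ off $K$, and take $y=\varphi x$ from Lemma 4. Up to an error $\varepsilon$, the vector $L(x+y_i-y)$ equals $(1-t(L))Lx+Ly_i$. This has norm at most $1$ on $K$ and at most $1+\varepsilon$ off $K$.

(3) The inequality $\ge$ holds because $M_0\subset W$ and $\lambda$ is a seminorm, dominated by $\|\cdot\|$, that vanishes on $M_0$.

Conversely, let $d$ exceed the maximum. Choose $w\in W$ with $\|x-w\|<d$, and $K$ with $\|Lx\|<d$ off $K$. Apply Lemma 4 to $\{w\}$ and put $y=\varphi w$. Up to an error $\varepsilon$, the vector $L(x-y)$ equals
$$t(L)\,L(x-w)+(1-t(L))\,Lx.$$
This has norm at most $d$ for every $L$. Thus $\operatorname{dist}(x,M_0)\le d+\varepsilon$.

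Finally, (B) implies (A), (A) implies $W=M$, and $W=M$ implies (B) by part 1. ∎

**Example: density in $X$ is not enough.** Let $X=\{x:\sum_{n\ge1}8^{-n}|x_n|^2<\infty\}$. Let $\mathcal L$ consist of the functionals $x_1$, $x_{n+1}-2x_n$ and $2^{-n-1}x_n$ for $n\ge1$, and let $\mathcal K$ consist of the finite sets. Then $M_0$ contains the finitely supported sequences, so it is dense in $X$. The functional
$$\lim_n2^{-n}x_n=\frac{x_1}2+\sum_{n\ge1}2^{-n-1}(x_{n+1}-2x_n)$$
has norm at most $1$ on $M$ and vanishes on $M_0$. For $x=(2^n)$ we obtain $\operatorname{dist}(x,M_0)\ge1$, whereas $\lambda(x)=1/2$. The second term in the distance formula is therefore needed.

**Example: $M_0$ need not be an M-ideal in $M$.** Werner [We, Section 4] asked whether $\mathrm{lip}_0(T)$ is an M-ideal in $\mathrm{Lip}_0(T)$ for every compact metric space $T$. Take $T=[0,1]\cup\{p\}$, with base point $0$ and with $p$ at distance $1$ from all other points. Then $\mathrm{lip}_0(T)$ is spanned by the unit vector $1_{\{p\}}$. The function with $f(t)=t$ and $f(p)=1/2$ has norm $1$, but
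$$\max_\pm\|f\pm1_{\{p\}}-c1_{\{p\}}\|\ge3/2$$
for every $c\in\mathbb R$. The three-ball criterion fails, so the answer is no.

**Example: product BMO.** In [P1], the need for a topology on $\mathcal L$ was the obstacle to treating product BMO. For the dyadic version, let $X=Y=\ell_2$, indexed by the dyadic rectangles $I\subset[0,1)^d$. For nonempty unions $\Omega$ of such rectangles, set $L_\Omega c=|\Omega|^{-1/2}(c_I1_{I\subset\Omega})_I$. Let $\mathcal K$ consist of $\emptyset$ and the sets $\{L_\Omega:|\Omega|\ge1/n\}$. Finite truncations verify (B), and they converge in norm on $M_0$. Hence $M_0$ is dyadic product VMO, its bidual is isometrically $M$, and
$$\operatorname{dist}(c,M_0)=\limsup_{|\Omega|\to0}\Big(\frac1{|\Omega|}\sum_{I\subset\Omega}|c_I|^2\Big)^{1/2}.$$

## 3. Selecting nearest points: proof of Theorem 2

We adapt the truncation idea behind the retractions in [L, K2]. A margin in the truncation levels will absorb the errors from Lemma 4.

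**Cut-offs.** By Theorem 1, $B_W$ is compact in $X$ and has a finite $1/k$-net $(y_l)\subset B_{M_0}$ for the $X$-norm. On the unit sphere of $W$ define
$$\sigma_kx=\frac{\sum_lp_l(x)y_l}{\sum_lp_l(x)},\qquad p_l(x)=(2/k-\|x-y_l\|_X)_+.$$
These maps satisfy the hypotheses of Lemma 4 on the sphere. Their positively homogeneous extensions to $W$ are Lipschitz. For part 2, use $\sigma_k=S_k$ instead.

Fix $0<\varepsilon\le1$ and put $\eta_j=\varepsilon2^{-j}$ and $\gamma_j=\eta_j^3/2$. By Lemma 4, we can choose inductively a cofinal sequence $\emptyset=K_0\subset K_1\subset\cdots$ in $\mathcal K$, convex combinations $\varphi_j$ of the $\sigma_k$, and functions $1_{K_{j-1}}\le t_j\le1_{K_j}$, such that the errors
$$e_j(x,L)=L\varphi_jx-t_j(L)Lx$$
satisfy $\|e_j(x,L)\|\le\gamma_j\|x\|$.

At step $j$, we also enlarge $K_j$ so that $\|L\varphi_ix\|\le\gamma_{j+1}\|x\|$ for $i\le j$ and $L\notin K_j$. This is possible because each $\varphi_i$ maps the sphere into a compact subset of $M_0$. Consequently,
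$$
\|e_i(x,L)\|\le\gamma_{\max(i,j)}\|x\|\qquad(L\in K_j\setminus K_{j-1},\ i\ge1).\tag{1}
$$

**Definition of $R$.** For $j\ge1$ put
$$N_j(x)=\sup_{L\notin K_{j-1}}\|Lx\|+\eta_j\|x\|,\qquad b_j(x)=\frac{\lambda(x)}{N_j(x)},$$
with $b_j(0)=0$ and $b_0\equiv0$. The norms $N_j$ decrease to $\lambda$. Thus the weights $\mu_i(x)=b_i(x)-b_{i-1}(x)$ are nonnegative. They vanish if $x\in M_0$ and sum to $1$ otherwise. In both cases
$$Rx=x-\sum_{i\ge1}\mu_i(x)(x-\varphi_ix)$$
belongs to $M_0$. The series converges absolutely.

Fix $L\in K_j\setminus K_{j-1}$ and write $t=t_j(L)$. Since $t_i(L)=0$ for $i<j$ and $t_i(L)=1$ for $i>j$,
$$
L(x-Rx)=\big(tb_{j-1}(x)+(1-t)b_j(x)\big)Lx-\sum_i\mu_i(x)e_i(x,L).\tag{2}
$$

**Best approximation.** Since $N_j(x)\ge(1+\eta_j)\|Lx\|$, the first term of (2) has norm at most $\lambda(x)/(1+\eta_j)$. We also have $\mu_i(x)\|x\|\le\lambda(x)/\eta_i$ and $\gamma_{\max(i,j)}\le\eta_i^2\eta_j/2$. By (1), the sum in (2) has norm at most $\lambda(x)\eta_j/2$. As
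$$\frac1{1+\eta_j}+\frac{\eta_j}2\le1,$$
we obtain $\|x-Rx\|\le\lambda(x)=\operatorname{dist}(x,M_0)$.

**Continuity.** Let $h=\|x-y\|$. From $b_iN_i=\lambda$ and $N_i\le(1+\varepsilon)\|\cdot\|$ we get
$$
|b_i(x)-b_i(y)|\,N_i(y)\le\big(1+(1+\varepsilon)b_i(x)\big)h\le3h.\tag{3}
$$
For $1\le i\le j$ we have $\|Ly\|\le N_i(y)$, so (3) gives
$$\|(1-b_i(x))Lx-(1-b_i(y))Ly\|\le(2+\varepsilon)h.$$
This also holds for $i=0$. Moreover, (3) gives $|\mu_i(x)-\mu_i(y)|\,\eta_i\|y\|\le6h$, and hence
$$\sum_i|\mu_i(x)-\mu_i(y)|\,\|e_i(y,L)\|\le3h\sum_i\eta_i^2\le\varepsilon h.$$
Combining these estimates with (2),
$$\|Rx-Ry\|\le(2+2\varepsilon)h+\sup_{i,L}\|e_i(x,L)-e_i(y,L)\|.$$

If the $\sigma_k$ are linear, the last term is at most $\varepsilon h$. This proves part 2, after replacing $\varepsilon$ by $\varepsilon/3$.

In general, on the ball of radius $\rho$, the last term is at most
$$\sup_i\min\{(1+\operatorname{Lip}\varphi_i)h,\ 2\rho\gamma_i\},$$
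which tends to $0$ with $h$. This proves part 1. ∎

## 4. The counterexample: proof of Theorem 3

We place Euclidean spaces at the vertices of a comb-shaped tree. The norm forces certain normalized traces at adjacent vertices to be close, as in the constructions of Enflo [E] and Davie [D]. A retraction would produce a trace near $1$ on the spine and traces tending to $0$ on distant teeth.

The use of constant sequences in the bidual is suggested by the linear lifting problem studied in [JO]. Averaging a nonlinear map to obtain linear ones is a standard idea; compare [GK].

### 4.1. Frames

For $n\ge1$, let $H_n=\mathbb R^{2^n}$ with Euclidean norm $|\cdot|$, and put
$$G_n=\mathbb F_2^{3n+6},\qquad\alpha_n=6\sqrt n\,2^{-n/2}.$$
The sequence $(\alpha_n)$ is nonincreasing.

**Lemma 5.** *There are unit vectors $f^s_{n,g}\in H_n$ and $h^s_{n,g}\in H_{n+1}$, for $n\ge1$, $s\in\{0,1\}$ and $g\in G_n$, with the following properties.*

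*(F1) For fixed $n,s$, the averages over $g$ of*
$$f^s_{n,g}\otimes f^s_{n,g},\qquad h^s_{n,g}\otimes h^s_{n,g},\qquad f^s_{n,g}\otimes h^s_{n,g}$$
*are $2^{-n}I$, $2^{-n-1}I$ and $0$, respectively.*

*(F2) Let $F_n$ be the labelled family of all these vectors lying in $H_n$, namely the $f^s_{n,g}$ and, if $n>1$, the $h^s_{n-1,g}$. Any two differently labelled members of $F_n$ have inner product of modulus at most $\alpha_n$.*

*Proof.* Independently for each $(n,s)$, choose $3\cdot2^n$ independent uniformly random affine functions $a_l:G_n\to\mathbb F_2$. Set
$$
f^s_{n,g}=2^{-n/2}\big((-1)^{a_l(g)}\big)_{l\le2^n},\qquad
h^s_{n,g}=2^{-(n+1)/2}\big((-1)^{a_l(g)}\big)_{l>2^n}.
$$
If the linear parts of the $a_l$ are distinct, orthogonality of characters gives (F1). The probability that they fail to be distinct for some $(n,s)$ is at most
$$2\sum_{n\ge1}\tfrac92\,4^n2^{-3n-6}=\tfrac9{64}.$$

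Each inner product in (F2) is an average of $2^n$ independent uniform signs. By Hoeffding's inequality, its modulus exceeds $\alpha_n$ with probability at most $2e^{-18n}$. Since $|F_n|\le2^{3n+8}$, the probability that (F2) fails anywhere is at most
$$\sum_{n\ge1}2^{6n+16}e^{-18n}<\tfrac1{10}.$$
Thus all the conditions hold simultaneously with positive probability. ∎

### 4.2. The space

The vertices of the tree are the pairs $(i,n)$ with $1\le n\le i$. We call $n$ the *level* of the vertex. The edges of level $n$ are:

* type $0$ (teeth): $(i,n)\to(i,n+1)$, for $i\ge n+1$;
* type $1$ (spine): $(n,n)\to(n+1,n+1)$.

Let $X$ be the Hilbert space of families $x=(x_{(i,n)})$ with $x_{(i,n)}\in H_n$ and
$$\|x\|_X^2=\sum_{(i,n)}2^{-i}|x_{(i,n)}|^2<\infty.$$
For a vertex $v$, write $Q_vx=x_v$. For an edge $e:v\to v'$ of level $n$ and type $s$, and for $g\in G_n$, define
$$\psi_{e,g}(x)=\alpha_n^{-1}\big(\langle x_v,f^s_{n,g}\rangle-\langle x_{v'},h^s_{n,g}\rangle\big).$$

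Let $\mathcal L$ consist of all $Q_v$ and $\psi_{e,g}$, regarded as operators into $Y=\ell_2$, with the discrete topology. This defines a pair $(M_0,M)$ in Perfekt's setting. Finitely supported families belong to $M_0$, and the inclusion $M\to X$ is compact. The space $M_0$ embeds isometrically in a $c_0$-sum of finite-dimensional spaces, and therefore isomorphically in $c_0$. By Theorem 1, $M_0^{**}=W$.

We can arrange that the big space is exactly $W$. The space $M_*$ is separable. Let $(\chi_k)$ list, with infinite repetition, a countable dense subset of the annihilator of $W$ in $M_*$. Choose $\xi_k\in X^*$ with $\|\xi_k-k\chi_k\|_{M^*}\le1/k$. Then $|\xi_k(x)|\le\|x\|/k$ on $W$, whereas $\sup_k|\xi_k(x)|=\infty$ on $M\setminus W$. Adding the $\xi_k$ to $\mathcal L$ therefore produces the pair $(M_0,W)$ with unchanged norm. This pair satisfies (B) by Theorem 1.

It remains to exclude Hölder maps $B_W\to M_0$ that fix $B_{M_0}$.

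For $u\in H_n$, let $J_nu$ have the value $u$ at $(n,n)$ and zero elsewhere. Let $D_nu$ have the value $u$ at every vertex of level $n$ and zero elsewhere. Any family equal to $u$ on some vertices of level $n$, and zero elsewhere, has norm at most
$$
p_n(u):=|u|+\alpha_n^{-1}\max_{f\in F_n}|\langle u,f\rangle|.\tag{4}
$$
In particular, the finite truncations of $D_nu$ are bounded in $M_0$. Thus $J_nu\in M_0$ and $D_nu\in W$.

**Lemma 6.** *Each of the following vectors has norm at most $2$:*
$$
D_nf^0_{n,g}+D_{n+1}h^0_{n,g},\qquad
J_nf^1_{n,g}+J_{n+1}h^1_{n,g},\qquad
J_nf^1_{n,g}+D_{n+1}h^1_{n,g}.
$$

*Proof.* Let $y$ be one of these vectors, with label $(s,g)$. Its coordinates have norm at most $1$. Only edges of levels $n-1$, $n$ and $n+1$ meet its support.

By (F2), the functionals of levels $n-1$ and $n+1$ have modulus at most $1$ at $y$. Those of level $n$ with label different from $(s,g)$ have modulus at most $(\alpha_n+\alpha_{n+1})/\alpha_n\le2$.

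Finally, on every edge $e$ of level $n$ and type $s$, the values of $y$ at the endpoints are $f^s_{n,g}$ and $h^s_{n,g}$. Hence $\psi_{e,g}(y)=\alpha_n^{-1}(1-1)=0$. ∎

For a vertex $v$ of level $n$ and a linear map $T:H_n\to M_0$, define
$$\tau_v(T)=2^{-n}\operatorname{tr}(Q_vT).$$
Let $e:v\to v'$ have level $n$ and type $s$, and let $T':H_{n+1}\to M_0$ also be linear. By (F1),
$$\tau_v(T)-\tau_{v'}(T')=\frac{\alpha_n}{|G_n|}\sum_{g\in G_n}\psi_{e,g}\big(Tf^s_{n,g}+T'h^s_{n,g}\big),$$
since the cross terms average to zero. Consequently,
$$
|\tau_v(T)-\tau_{v'}(T')|\le\alpha_n\max_g\|Tf^s_{n,g}+T'h^s_{n,g}\|.\tag{5}
$$

### 4.3. Averaging a retraction

Suppose that a $\theta$-Hölder map $B_W\to M_0$ fixes $B_{M_0}$. Compose it with the $2$-Lipschitz radial retraction of $W$ onto $B_W$. We obtain a bounded map $R:W\to M_0$ and a constant $\Lambda$ such that
$$
\|Rx-Ry\|\le\Lambda\|x-y\|^\theta,\qquad
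\|Rz-z\|=(\|z\|-1)_+\le\|z\|^2\quad(z\in M_0).\tag{6}
$$

Let $u_n,w_n$, for $n\ge1$, be independent centered Gaussian vectors in $H_n$ with covariance $2^{-n}I$. Thus $\mathbb E|u_n|^2=1$ and $\mathbb E|u_n|^4\le3$. The maximum modulus of $m\ge2$ standard Gaussian variables has $L^4$-norm $O(\sqrt{\log m})$. Since $|F_n|\le2^{3n+8}$, there is an absolute constant $C_0$ with
$$
\|p_n(u_n)\|_{L^4}=\|p_n(w_n)\|_{L^4}\le C_0.\tag{7}
$$

Put $r=1+2/\theta$ and $\delta_n=n^{-r}$. Fix an integer $N\ge2$, and set $a_N=1/N$ and $a_n=\delta_n$ for $n>N$. Define the random vector
$$\mathbf x=\sum_{n\ge N}\big(a_nJ_nu_n+\delta_nD_nw_n\big).$$
By (4) and (7), the series converges absolutely almost surely and in $L^2$. Its sum is a Gaussian vector in a separable subspace of $W$.

For $n\ge N$, define linear maps $A_n,B_n:H_n\to M_0$ by the Bochner integrals
$$
A_nu=\frac{2^n}{a_n}\,\mathbb E\big[\langle u_n,u\rangle R\mathbf x\big],\qquad
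B_nu=\frac{2^n}{\delta_n}\,\mathbb E\big[\langle w_n,u\rangle R\mathbf x\big].
$$

**Lemma 7.** *There is a summable sequence $(\kappa_n)$, independent of $N$, such that*
$$|\tau_v(T)-\tau_{v'}(T')|\le\kappa_n$$
*for every edge $v\to v'$ of level $n\ge N$, in each of the following cases:*

* *the edge has type $0$ and $(T,T')=(B_n,B_{n+1})$;*
* *the edge has type $1$ and $(T,T')=(A_n,A_{n+1})$;*
* *the edge has type $1$ and $(T,T')=(A_n,B_{n+1})$.*

*Proof.* Let $s$ be the type of the edge. Fix $g$ and abbreviate $f=f^s_{n,g}$ and $h=h^s_{n,g}$. In each case,
$$Tf+T'h=\mathbb E[\zeta R\mathbf x]$$
for a centered real Gaussian variable $\zeta$. In the third case, for example,
$$\zeta=\frac{2^n}{a_n}\langle u_n,f\rangle+\frac{2^{n+1}}{\delta_{n+1}}\langle w_{n+1},h\rangle,
\qquad \mathbb E[\zeta\mathbf x]=J_nf+D_{n+1}h.$$
In all three cases, $y:=\mathbb E[\zeta\mathbf x]$ is the corresponding vector of Lemma 6, so $\|y\|\le2$. The variance $\sigma^2$ of $\zeta$ satisfies
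$$0<\sigma^2\le3\cdot2^n(n+1)^{2r}.$$

The vector $\mathbf x'=\mathbf x-\sigma^{-2}\zeta y$ and the variable $\zeta$ are jointly Gaussian and uncorrelated, hence independent. Therefore $\mathbb E[\zeta R\mathbf x']=0$. By (6),
$$
\|Tf+T'h\|=\big\|\mathbb E[\zeta(R\mathbf x-R\mathbf x')]\big\|
\le2\Lambda\sigma^{-2\theta}\,\mathbb E|\zeta|^{1+\theta}\le2\Lambda\sigma^{1-\theta}.
$$
In view of (5), we may take
$$\kappa_n=2\Lambda\alpha_n\big(3\cdot2^n(n+1)^{2r}\big)^{(1-\theta)/2}=O\big(n^{r+1/2}2^{-\theta n/2}\big).$$
This sequence is summable and independent of $N$. ∎

### 4.4. The contradiction

Fix $i>N$ and apply Lemma 7 along the following path.

1. Follow the spine from $(N,N)$ to $(i-1,i-1)$, using the maps $A_n$.
2. Cross to $(i,i)$, using the pair $(A_{i-1},B_i)$.
3. Follow the tooth from $(i,i)$ to $(i,N)$, using the maps $B_n$.

The path has at most two edges of each level, so
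$$|\tau_{(N,N)}(A_N)-\tau_{(i,N)}(B_N)|\le2\sum_{n\ge N}\kappa_n.$$
Since $B_N$ takes values in $M_0$, we have $Q_{(i,N)}B_Nu\to0$ as $i\to\infty$ for each $u\in H_N$. Hence $\tau_{(i,N)}(B_N)\to0$, and
$$
|\tau_{(N,N)}(A_N)|\le2\sum_{n\ge N}\kappa_n.\tag{8}
$$

On the other hand, let $\mathbf z=N^{-1}J_Nu_N$, which takes values in $M_0$. Then
$$
\tau_{(N,N)}(A_N)=N\,\mathbb E\langle Q_{(N,N)}R\mathbf x,u_N\rangle,\qquad
N\,\mathbb E\langle Q_{(N,N)}\mathbf z,u_N\rangle=1.
$$
By (4) and (7),
$$
(\mathbb E\|\mathbf x-\mathbf z\|^2)^{1/2}\le2C_0\sum_{n\ge N}n^{-r}=O(N^{-2/\theta}),\qquad
(\mathbb E\|\mathbf z\|^4)^{1/2}\le C_0^2N^{-2}.
$$
By (6), $\|R\mathbf x-\mathbf z\|\le\Lambda\|\mathbf x-\mathbf z\|^\theta+\|\mathbf z\|^2$. The Cauchy–Schwarz and Jensen inequalities now give
$$
|\tau_{(N,N)}(A_N)-1|\le N\,(\mathbb E\|R\mathbf x-\mathbf z\|^2)^{1/2}=O(1/N).\tag{9}
$$
For large $N$, estimates (8) and (9) are incompatible. Thus no such Hölder map exists.

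In particular, $M_0$ is not a Lipschitz retract of $W=M_0^{**}$. This property is invariant under linear isomorphisms, so it holds for a closed subspace of $c_0$. Theorem 3 is proved. ∎

**Remarks.** The proof uses $R$ only on the closed span of $M_0$ and the spaces $D_nH_n$. Thus $M_0$ already fails to be a Lipschitz retract of a separable subspace of its bidual. Complexification gives a complex example, since one can restrict a retraction to real vectors and take real parts. The theorem does not settle the separable problem for uniformly continuous retractions: by Theorem 2, this example has one on the unit ball.
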